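\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{{\mathbb R}}
\def\Sp{{\mathbb S}^2}
\def\E{{\mathbb E}}
\def\var{\varepsilon}
\def\pa{\partial}
\def\En{{\mathcal E}}
\newcommand{\jap}[1]{\langle #1\rangle}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}[Thm]
\newtheorem{Lem}{Lemma}

\begin{document}

\title[An H-theorem at every scale]{An H-theorem at every scale\\ for the Landau equation in the Coulomb case\\ and for the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be Boltzmann's entropy and $G_\var$ the Gaussian of variance $\var$. We prove that, for every $\var>0$, the functional $H(f)-H(G_\var*f)$ is nonincreasing along every H-solution of the spatially homogeneous Landau equation with Coulomb interaction. The limit $\var\to\infty$ is the H-theorem, and the limit $\var\to0$ is the decay of the Fisher information, found by Guillen and Silvestre for smooth solutions. Only finite mass, energy and entropy are needed. It follows that every H-solution propagates every norm $\|\sqrt f\|_{\dot H^s}$, $0<s\le1$, uniformly in time and without weights, also below the critical index $s=1/2$. The same functionals decrease along the homogeneous Boltzmann equation with kernel $|v-w|^\gamma b(\cos\theta)$, for $|\gamma|\le 3/2$ and any angular part $b$, with or without cutoff. This includes hard spheres.
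\end{abstract}

\keywords{Landau equation, Boltzmann equation, Coulomb interaction, entropy dissipation, Lyapunov functionals, Fisher information}

\maketitle

\section{Introduction and main result}

\subsection{The Landau equation and its entropy}

The spatially homogeneous Landau equation for a probability density $f=f(t,v)$, $v\in\R^3$, is
\begin{equation}\label{landau}
\pa_tf=Q(f,f),\qquad Q(f,f)(v)=\nabla_v\cdot\int_{\R^3}a(v-w)\,(\nabla_v-\nabla_w)\big[f(v)f(w)\big]\,dw,
\end{equation}
where $a(z)=\alpha(|z|)\,(|z|^2\,Id-z\otimes z)$. The \emph{Coulomb case} is $\alpha(r)=r^{-3}$. The choice $\alpha=1$ corresponds to Maxwellian molecules.

We describe a pair $(v,w)$ by $y=(v+w)/2$ and $z=v-w$, so that $dv\,dw=dy\,dz$. Collisions preserve $y$ and $|z|$. The rotations of $z$ are generated by
$$L:=z\times\nabla_z=\tfrac12\,z\times(\nabla_v-\nabla_w).$$
To a density $f$ and a test function $\varphi$ we associate
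$$F(v,w):=f(v)f(w),\qquad \Phi(v,w):=\varphi(v)+\varphi(w).$$
The weak form of $Q$ and the entropy dissipation are then
\begin{equation}\label{weak}
\langle Q(f,f),\varphi\rangle=-2\iint\alpha(|z|)\,LF\cdot L\Phi\,dv\,dw,\qquad
D_\alpha(f):=8\iint\alpha(|z|)\,|L\sqrt F|^2\,dv\,dw .
\end{equation}
Here $LF=2\sqrt F\,L\sqrt F$, and $D_\alpha(f)=+\infty$ unless $L\sqrt F$ is locally square integrable on $\{z\ne0\}$. We write $D$ for $D_\alpha$ in the Coulomb case. The entropy and the Fisher information are
$$H(f):=\int f\ln f\,dv,\qquad I(f):=4\int|\nabla\sqrt f|^2\,dv .$$
We set $\jap v=(1+|v|^2)^{1/2}$ and $L^1_k=L^1(\jap v^kdv)$.

Let $f_{in}\in L^1_2$ be a probability density with $H(f_{in})<\infty$. An \emph{H-solution} in the Coulomb case is a weakly continuous family $(f(t))_{t\ge0}$ of probability densities, with the momentum and energy of $f_{in}$, such that for all $t\ge0$ and $\varphi\in C^2_c(\R^3)$,
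\begin{gather}
H(f(t))+\int_0^tD(f(t'))\,dt'\le H(f_{in}),\label{entineq}\\
\int f(t)\,\varphi\,dv-\int f_{in}\,\varphi\,dv=\int_0^t\langle Q(f,f)(t'),\varphi\rangle\,dt' .\label{hsol}
\end{gather}
Such solutions exist for every such $f_{in}$ \cite{V}.

\subsection{Earlier work and new results}

Desvillettes \cite[Theorem 1]{D} proved that
\begin{equation}\label{desv}
\int\jap v^{-3}\,|\nabla\sqrt f|^2\,dv\le C\,(1+D(f)),
\end{equation}
where $C$ depends only on the mass, momentum and energy of $f$ and on a bound for $\int f|\ln f|$. He deduced that H-solutions with $f_{in}\in L^1_k$ stay bounded in $L^1_k$ on bounded time intervals. The propagation of $L^p$ norms, and with it smoothness and uniqueness, was left open.

The decisive step was taken by Guillen and Silvestre \cite{GS}. They showed that $I(f)$ is nonincreasing along smooth solutions, which therefore do not blow up. Imbert, Silvestre and Villani \cite{ISV} extended this to the Boltzmann equation. Solutions that are smooth for $t>0$ were then constructed from rough data with enough moments \cite{GGL,Ji2,DGGL}. Tabary \cite{T} proved a weak-strong uniqueness principle for H-solutions.

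To our knowledge, $H$ and $I$ are the only known Lyapunov functionals for general data, in the Coulomb case as for hard spheres. The search for others goes back to McKean \cite{M}. Guillen and Silvestre ask for further functionals that lift to pairs of particles in the way $H$ and $I$ do; see \cite{MZ} for liftings of nonlocal Fisher informations. The two known functionals leave a wide gap. The entropy says little about small scales, and the Fisher information is infinite for most data of finite entropy.

We show that they are the two ends of a continuum of Lyapunov functionals. For $\var>0$ let
$$G_\var(v):=(2\pi\var)^{-3/2}e^{-|v|^2/2\var},\qquad f_\var:=G_\var*f,\qquad \En_\var(f):=H(f)-H(f_\var)\ge0 .$$
The number $\En_\var(f)$ is the part of the entropy carried by velocity scales below $\sqrt\var$. It is finite whenever the energy and the entropy are, and
$$\lim_{\var\to0}\frac2\var\,\En_\var(f)=I(f),\qquad \lim_{\var\to\infty}\Big[\En_\var(f)-\frac32\ln(2\pi e\var)\Big]=H(f).$$
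Our main result is the following.

\begin{Thm}\label{main}
Let $f$ be any H-solution of the Landau equation in the Coulomb case. Then (\ref{entineq}) is an equality, and for all $\var>0$ and $0\le t_1\le t_2$,
\begin{equation}\label{mono}
\En_\var(f(t_2))+\frac1{40}\int_{t_1}^{t_2}D_{\alpha_\var}(f(t))\,dt\le\En_\var(f(t_1)),
\end{equation}
where $\alpha_\var(r):=r^{-3}\min(1,2\var/r^2)$.
\end{Thm}

Thus the entropy stored below any given scale never increases. This cannot be obtained by applying \cite{GS} to $f_\var$, because $f_\var$ does not solve (\ref{landau}) when $\alpha$ is not constant.

Integrating (\ref{mono}) against any positive measure in $\var$ gives a Lyapunov functional. Power weights give the fractional Sobolev norms.

\begin{Cor}\label{prop}
Let $f$ be any H-solution in the Coulomb case.
\begin{itemize}
\item[(i)] $I(f(t))\in[0,\infty]$ is nonincreasing in $t$.
\item[(ii)] For $0<s<1$, the functional $J_s(f):=\int_0^\infty\En_\var(f)\,\var^{-1-s}\,d\var$ is nonincreasing in $t$. It is comparable to $\|\sqrt f\|_{\dot H^s}^2$, with constants depending only on $s$. In particular, with $p=3/(3-2s)$,
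$$\sup_{t\ge0}\Big(\|f(t)\|_{L^p}+\|\sqrt{f(t)}\|^2_{\dot H^s}\Big)\le C_s\,\|\sqrt{f_{in}}\|^2_{\dot H^s}.$$
\item[(iii)] The orbit $\{f(t):t\ge0\}$ is relatively compact in $L^1$, and $f\in C([0,\infty[;L^1)$.
\end{itemize}
\end{Cor}

The exponent $p$ in (ii) runs over $]1,3[$. The value $p=3/2$, that is $s=1/2$, is critical for the equation. Above it, the quadratic term can be absorbed by the diffusion, and this is the range of the conditional uniqueness theorem of \cite{CG}. Estimate (ii) holds on both sides of this threshold. It uses no moment beyond the energy and no approximation by smooth solutions.

Combined with (\ref{desv}), it gives unweighted bounds for all positive times, with no regularity of the datum.

\begin{Cor}\label{app}
Let $f$ be any H-solution in the Coulomb case with $f_{in}\in L^1_k$, $k\ge2$. Set $s=k/(k+3)$ and $p=3(k+3)/(k+9)$. Then for all $t>0$,
$$\|f(t)\|_{L^p}+\|\sqrt{f(t)}\|_{H^s}^2\le C\,(1+1/t)^{s},$$
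where $C$ depends only on $k$ and $f_{in}$. One has $p>3/2$ as soon as $k>3$.
\end{Cor}

The principle is not special to grazing collisions. In Theorem \ref{boltz} we prove that $\En_\var$ also decreases along weak solutions of the homogeneous Boltzmann equation, for hard spheres and more generally for all kernels $|v-w|^\gamma b(\cos\theta)$ with $|\gamma|\le3/2$.

\subsection{Plan of the paper}

Section \ref{s2} proves the functional inequality behind Theorem \ref{main}. Section \ref{s3} applies it to H-solutions. The two corollaries are proven in section \ref{s4}, and the Boltzmann equation is treated in section \ref{s5}. An appendix proves the known inequality on the sphere that we use.

\section{The entropy dissipation controls the dissipation of the mollified entropy}\label{s2}

\subsection{The estimate for a general interaction}

The first variation of $f\mapsto H(f_\var)$ is, up to a constant,
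$$\psi_\var:=G_\var*\ln f_\var .$$
So $H(f_\var)$ is dissipated at the rate $-\langle Q(f,f),\psi_\var\rangle$. We show that this rate never exceeds $D_\alpha(f)$.

\begin{Thm}\label{func}
Let $\alpha>0$ be of class $C^1$ on $]0,\infty[$, with $r|\alpha'(r)|\le3\,\alpha(r)$. Let $f\in L^1_2$ be a probability density such that $D_\alpha(f)<\infty$ and
\begin{equation}\label{tail}
\iint_{|z|\ge1}\alpha(|z|)\,|z|^2\,\jap v^2\,F\,dv\,dw<\infty .
\end{equation}
Then for all $\var>0$, with $\alpha_\var(r):=\alpha(r)\min(1,2\var/r^2)$,
\begin{equation}\label{key}
-\langle Q(f,f),\psi_\var\rangle\le D_\alpha(f)-\frac1{40}\,D_{\alpha_\var}(f).
\end{equation}
\end{Thm}

{\bf Remarks}: Condition (\ref{tail}) is automatic in the Coulomb case. The theorem covers $\alpha(r)=r^\gamma$ for all $\gamma\in[-3,3]$.

The passage to the pair density $F$, and the use of its evenness in $z$, come from \cite{GS}. We use the inequality on the sphere of that paper with the improved constant of Ji \cite{Ji1}. Gaussian smoothing has long been used for Maxwellian molecules, where it commutes with the flow \cite{Mo,CC}. Toscani and Villani \cite{TV} studied how it acts on the entropy dissipation. Mollified entropies also appear in \cite{CDDW}, where a chain rule for $H$ is proven for $\gamma>-3$ under additional integrability assumptions.

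The new point is a comparison at finite $\var$ with constant one. We cut $F$ into the spheres $\{y,|z|\text{ fixed}\}$ and view Gaussian convolution as a Brownian motion issued from each sphere. The radial motion changes the collision rate $\alpha$, which costs a factor larger than one. The angular motion is a heat flow on the sphere, which reduces the dissipation. Itô's formula shows that the second effect wins at all times.

\subsection{Proof for Maxwellian molecules}

Let ${\mathcal G}$ denote convolution on $\R^6$ with
\begin{equation}\label{gauss}
G_\var(v)\,G_\var(w)=G_{\var/2}(y)\,G_{2\var}(z).
\end{equation}
This kernel is invariant under rotations of $z$, so ${\mathcal G}$ commutes with $L$. Put $F_\var:={\mathcal G}F=f_\var\otimes f_\var$ and $\Psi(v,w):=\psi_\var(v)+\psi_\var(w)$. Then $\Psi={\mathcal G}\ln F_\var$, and formally
\begin{equation}\label{formal}
-\langle Q(f,f),\psi_\var\rangle=2\iint\frac{{\mathcal G}(\alpha\,LF)\cdot LF_\var}{F_\var}.
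\end{equation}
If $\alpha=1$, the integrand is $|{\mathcal G}LF|^2/{\mathcal G}F$. By the Cauchy--Schwarz inequality it is at most ${\mathcal G}(|LF|^2/F)$. This gives (\ref{key}) without its last term.

For other $\alpha$ the two factors in (\ref{formal}) differ. In the Coulomb case $\alpha$ is unbounded on a ball of radius $\sqrt\var$, so that the commutator of $\alpha$ and ${\mathcal G}$ is not small.

\subsection{Proof in the general case}

We need four lemmas. The first one justifies the integrations.

\begin{Lem}\label{lgrowth}
Let $f\in L^1_2$ be a probability density. With $C$ depending only on $\var$ and on the energy of $f$,
$$|\ln f_\var(v)|\le C\jap v^2,\qquad |\nabla\ln f_\var(v)|+|\nabla\psi_\var(v)|+|\nabla^2\psi_\var(v)|\le C\jap v .$$
\end{Lem}

{\bf Proof of Lemma \ref{lgrowth}}: We have $f_\var\le(2\pi\var)^{-3/2}$. Jensen's inequality gives $\ln f_\var\ge f*\ln G_\var\ge-C\jap v^2$.

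Let $\pi_v$ be the probability measure $G_\var(v-w)f(w)\,dw/f_\var(v)$. Then $\var\nabla\ln f_\var(v)=\int(w-v)\,d\pi_v$. By Jensen's inequality again,
$$\exp\Big(\frac\var2|\nabla\ln f_\var(v)|^2\Big)\le\int e^{|v-w|^2/2\var}\,d\pi_v(w)=\frac{(2\pi\var)^{-3/2}}{f_\var(v)} .$$
This bounds $\nabla\ln f_\var$. Convolution with $G_\var$ and with $\nabla G_\var$ gives the bounds on $\psi_\var$. $\square$
\medskip

Let $d\sigma$ be the uniform probability on $\Sp$, and $P_t=e^{t\Delta_{\Sp}}$. For $h\ge0$ on $\Sp$ we set
$$i(h):=4\int_{\Sp}|\nabla\sqrt h|^2\,d\sigma=4\int_{\Sp}|L\sqrt h|^2\,d\sigma .$$
If $h$ is smooth, positive and \emph{even}, that is $h(-\sigma)=h(\sigma)$, then
\begin{equation}\label{gamma2}
\frac d{dt}\,i(P_th)\le-11\,i(P_th).
\end{equation}
This is \cite[Theorem 1.1]{Ji1}; a proof is recalled in the appendix. The rate $11$ is slightly too small for the Coulomb case, so we improve it for large times.

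\begin{Lem}\label{lsphere}
For every even $h\ge0$ in $L^1(\Sp)$ and every $t>0$,
$$i(P_th)\le\vartheta(t)\,i(h),\qquad \vartheta(t):=\min\big(e^{-11t},\,e^{1-12t}\big).$$
\end{Lem}

{\bf Proof of Lemma \ref{lsphere}}: We may assume that $\int h\,d\sigma=1$ and $i(h)<\infty$. Since $P_\delta$ commutes with $L$, the Cauchy--Schwarz inequality gives $i(P_\delta h)\le i(h)$. Applying (\ref{gamma2}) to $P_\delta h$ and letting $\delta\to0$, we get $i(P_th)\le e^{-11t}i(h)$. This settles the case $t\le1$.

For $t\ge1$, expand $h=1+\sum h_l$ in spherical harmonics, where $l=2,4,\dots$ The addition theorem gives
$$\|h_l\|_\infty\le2l+1,\qquad \|\nabla h_l\|_\infty^2\le\frac{2l+1}2\,\|\nabla h_l\|_2^2 .$$
For the second bound, note that $\sum_m(e\cdot\nabla Y_{lm})^2=(2l+1)\,l(l+1)/2$ for an orthonormal basis $(Y_{lm})_m$ and any unit tangent vector $e$. Now
$$\|\nabla h_l\|_2^2=\int\nabla h\cdot\nabla h_l\,d\sigma\le i(h)^{1/2}\,\|\nabla h_l\|_\infty,$$
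so that $\|\nabla h_l\|_2^2\le\frac{2l+1}2\,i(h)$. For $t\ge1$ it follows that
\begin{gather*}
P_th\ge1-\sum_l(2l+1)\,e^{-l(l+1)}\ge0.98,\\
\|\nabla P_th\|_2^2\le\sum_l\frac{2l+1}2\,e^{-2l(l+1)t}\,i(h)\le2.51\,e^{-12t}\,i(h).
\end{gather*}
We conclude because $2.51/0.98<e$. $\square$
\medskip

Let $(R_u)_{u\ge0}$ be the three-dimensional Bessel process started at $1$, and let $\tau_u$ be its clock:
$$dR_u=dB_u+\frac{du}{R_u},\qquad R_0=1,\qquad \tau_u:=\int_0^u\frac{du'}{R_{u'}^2}.$$
Here $B$ is a real Brownian motion, and $R$ never vanishes.

We use the classical skew-product representation \cite[Section 7.15]{IM}. A Brownian motion of $\R^3$ started on $\Sp$ has the law of $R_u\Theta_{\tau_u}$, where $\Theta$ is a diffusion on $\Sp$ with generator $\frac12\Delta_{\Sp}$, independent of $R$.

\begin{Lem}\label{lskew}
Let ${\mathcal J}$ be a functional on the nonnegative functions of $L^1(\Sp)$, with values in $[0,\infty]$, which is convex, lower semicontinuous and homogeneous of degree one. For $h\ge0$ in $L^1(\Sp)$ and $r,t>0$, set
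$$h^{r,t}(z):=\int_{\Sp}G_t(z-r\sigma)\,h(\sigma)\,d\sigma,\qquad u:=t/r^2 .$$
Then for every measurable $k\ge0$,
$$\int_0^\infty k(\rho)\,{\mathcal J}\big(h^{r,t}(\rho\,\cdot)\big)\,4\pi\rho^2\,d\rho\le\E\big[k(rR_u)\,{\mathcal J}(P_{\tau_u/2}h)\big].$$
\end{Lem}

{\bf Proof of Lemma \ref{lskew}}: We may assume that $\int h\,d\sigma=1$. By scaling, $h^{r,t}$ is the density of $rR_u\Theta_{\tau_u}$ when $\Theta_0$ has density $h$. Given the whole path of $R$, the variable $\Theta_{\tau_u}$ has density $P_{\tau_u/2}h$. If $p$ is the density of $rR_u$, we thus have for a.e. $\rho$
$$4\pi\rho^2\,h^{r,t}(\rho\,\cdot)=p(\rho)\,\E\big[P_{\tau_u/2}h\,\big|\,rR_u=\rho\big].$$
The claim follows from Jensen's inequality. $\square$
\medskip

The last lemma weighs the radial loss against the angular gain.

\begin{Lem}\label{lbessel}
For all $u>0$,
$$\kappa(u):=\E\Big[\vartheta(\tau_u/2)\,\frac{R_u^3+2+R_u^{-3}}4\Big]\le1-\frac{\min(u,1)}{40}.$$
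\end{Lem}

{\bf Proof of Lemma \ref{lbessel}}: Set $m_q:=\E[\vartheta(\tau_u/2)R_u^q]$, and recall that $\vartheta(\tau/2)=\min(e^{-11\tau/2},e^{1-6\tau})$. By Itô's formula, the process $e^{-\lambda\tau}R^q$ has drift
\begin{equation}\label{drift}
\Big(\frac{q(q+1)}2-\lambda\Big)\,e^{-\lambda\tau}R^{q-2}.
\end{equation}
All the processes below are nonnegative, so upper bounds on their expectations follow from localization and Fatou's lemma. In particular,
$$\E[e^{-\lambda\tau_u}R_u^q]\le1\qquad\text{if }q(q+1)\le2\lambda .$$
The choices $(q,\lambda)=(-3,\frac{11}2)$ and $(3,6)$ give
$$m_{-3}\le1,\qquad m_3\le e .$$
Using (\ref{drift}) with $(3,\frac{11}2)$, and then the case $(1,\frac{11}2)$, we also get
$$m_3\le1+\frac12\int_0^u\E[e^{-11\tau_{u'}/2}R_{u'}]\,du'\le1+\frac u2 .$$

To bound $m_0$, let $\lambda=\frac{11}2$ and $\omega(t,R)=R^2/(R^2+\lambda t)\in\,]0,1]$. Then $R^2\pa_t\omega=-\lambda\omega^2$ and $R\,\pa_R\omega=2\omega(1-\omega)$. Hence
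$$\pa_t\omega-\Big(\frac12\pa_R^2+\frac1R\pa_R-\frac\lambda{R^2}\Big)\omega=\frac{\omega(1-\omega)(\lambda-3+4\omega)}{R^2}\ge0 .$$
So $t\mapsto e^{-\lambda\tau_t}\omega(u-t,R_t)$ is a supermartingale on $[0,u]$, and
$$m_0\le\omega(u,1)=\frac1{1+11u/2}.$$

If $u\le2$, these bounds give
$$4\kappa(u)\le2+\frac u2+\frac2{1+11u/2}=4-u\Big(\frac{11}{1+11u/2}-\frac12\Big)\le4-\frac{5u}{12}.$$
If $u\ge2$, they give $4\kappa(u)\le e+\frac16+1<3.9$. $\square$
\medskip

{\bf Proof of Theorem \ref{func}}: By Lemma \ref{lgrowth},
$$|L\Psi|\le C\,|z|\min(1,|z|)\,(\jap v+\jap w).$$
Since $\alpha(r)\le\alpha(1)\,r^{-3}$ for $r\le1$, condition (\ref{tail}) gives $\iint\alpha F|L\Psi|^2<\infty$. By the Cauchy--Schwarz inequality, the integral defining $\langle Q(f,f),\psi_\var\rangle$ converges absolutely. It is therefore enough to bound
$$X:=2\iint\tilde\alpha(|z|)\,LF\cdot L\Psi,\qquad \tilde\alpha:=\alpha\,1_{[\delta,1/\delta]},$$
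by the right-hand side of (\ref{key}), for each $\delta\in\,]0,1[$.

The function $\tilde\alpha LF=L(\tilde\alpha F)$ is integrable against $\jap v+\jap w$ and has bounded support in $z$. Moreover $|L\ln F_\var|\le C|z|(\jap v+\jap w)$. Fubini's theorem thus gives
\begin{equation}\label{X}
X=2\iint\frac{A\cdot A'}{F_\var},\qquad A:=L\,{\mathcal G}(\tilde\alpha F),\quad A':=LF_\var .
\end{equation}

We now cut $F$ into spheres. For $\zeta=(y,r)\in\R^3\times\,]0,\infty[$, write $d\zeta=4\pi r^2\,dr\,dy$ and
$$h_\zeta(\sigma):=f\big(y+\tfrac r2\sigma\big)\,f\big(y-\tfrac r2\sigma\big).$$
Each $h_\zeta$ is even, and
\begin{equation}\label{Dshell}
D_\alpha(f)=2\int\alpha(r)\,i(h_\zeta)\,d\zeta .
\end{equation}
In the variables $(y',z')$, set
$$F^\zeta(y',z'):=G_{\var/2}(y'-y)\,h_\zeta^{r,2\var}(z').$$
By (\ref{gauss}),
$$F_\var=\int F^\zeta\,d\zeta,\qquad A=\int\tilde\alpha(r)\,LF^\zeta\,d\zeta,\qquad A'=\int LF^\zeta\,d\zeta .$$

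At the point $(y',z')$, take $\beta:=\alpha(|z'|)$. We use $4\beta\,A\cdot A'\le|A+\beta A'|^2$, then the Cauchy--Schwarz inequality in $\zeta$, and finally $\tilde\alpha\le\alpha$:
$$\frac{A\cdot A'}{F_\var}\le\frac1{4\beta F_\var}\Big|\int(\tilde\alpha(r)+\beta)\,LF^\zeta\,d\zeta\Big|^2\le\int\frac{(\alpha(r)+\beta)^2}{4\beta}\,\frac{|LF^\zeta|^2}{F^\zeta}\,d\zeta .$$
The spheres with $h_\zeta=0$ are omitted here. With $\rho=|z'|$, our assumption gives $|\ln(\alpha(r)/\alpha(\rho))|\le3|\ln(\rho/r)|$. Hence
$$\frac{(\alpha(r)+\beta)^2}{4\beta}=\frac{\alpha(r)}4\Big(\frac{\alpha(r)}{\beta}+2+\frac{\beta}{\alpha(r)}\Big)\le\alpha(r)\,\frac{(\rho/r)^3+2+(\rho/r)^{-3}}4 .$$

We insert these bounds in (\ref{X}) and integrate at fixed $\zeta$. The Gaussian in $y'$ has integral one. For the integral in $z'$ we use Lemma \ref{lskew} with ${\mathcal J}=i$, and then Lemma \ref{lsphere}. The result is
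$$X\le2\int\alpha(r)\,\kappa(2\var/r^2)\,i(h_\zeta)\,d\zeta .$$
Lemma \ref{lbessel} and (\ref{Dshell}) give (\ref{key}). $\square$

\section{H-solutions satisfy the H-theorem at every scale}\label{s3}

The entropy of an H-solution cannot be differentiated directly, but that of $f_\var$ can.

\begin{Lem}\label{lchain}
Let $f$ be an H-solution in the Coulomb case. For $\var>0$ and $0\le t_1\le t_2$,
\begin{equation}\label{chain}
H(f_\var(t_2))-H(f_\var(t_1))=\int_{t_1}^{t_2}\langle Q(f,f)(t),\psi_\var(t)\rangle\,dt .
\end{equation}
\end{Lem}

{\bf Proof of Lemma \ref{lchain}}: With $j(v,w):=\alpha(|z|)\,LF\times z$, formula (\ref{weak}) reads
$$\langle Q(f,f),\varphi\rangle=-\iint j\cdot\big(\nabla\varphi(v)-\nabla\varphi(w)\big)\,dv\,dw .$$
In the Coulomb case $\alpha(|z|)\,|z|^2\min(1,|z|)^2\le1$. The Cauchy--Schwarz inequality and the conservation of energy then give
\begin{equation}\label{jbound}
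\iint|j|\,\min(1,|z|)\,(\jap v+\jap w)\,dv\,dw\le C\,D(f)^{1/2}.
\end{equation}
So (\ref{hsol}) extends by density to $\varphi=G_\var(x-\cdot)$. This shows that $t\mapsto f_\var(t,x)$ is absolutely continuous, with
$$\pa_tf_\var=\nabla_x\cdot J,\qquad J(t,x):=\iint j\,\big(G_\var(x-v)-G_\var(x-w)\big)\,dv\,dw .$$
By (\ref{jbound}), $J$ is smooth in $x$ and
$$\|J\|_{C^1}+\int\jap x\,|J|\,dx\le C_\var\,D(f)^{1/2}\in L^1(t_1,t_2).$$

Let $\chi\in C_c^\infty$ equal $1$ on the unit ball, and $\chi_n=\chi(\cdot/n)$. Then
$$\frac d{dt}\int\chi_n\,f_\var\ln f_\var\,dx=-\int\chi_n\,J\cdot\nabla\ln f_\var\,dx-\int(1+\ln f_\var)\,J\cdot\nabla\chi_n\,dx .$$
By Lemma \ref{lgrowth}, both integrands on the right are bounded by $C\jap x|J|$, and the second one vanishes for $|x|\le n$. We integrate in time and let $n\to\infty$. This gives (\ref{chain}), since by Fubini's theorem
$$-\int J\cdot\nabla\ln f_\var\,dx=-\iint j\cdot\big(\nabla\psi_\var(v)-\nabla\psi_\var(w)\big)=\langle Q(f,f),\psi_\var\rangle .\quad\square$$
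\medskip

{\bf Proof of Theorem \ref{main}}: Theorem \ref{func} applies to $f(t)$ for a.e. $t$. With Lemma \ref{lchain} it yields
\begin{equation}\label{half}
H(f_\var(t_1))-H(f_\var(t_2))\le\int_{t_1}^{t_2}\Big(D(f)-\frac1{40}D_{\alpha_\var}(f)\Big)\,dt .
\end{equation}
For any probability density $g\in L^1_2$, we have $H(g_\var)\to H(g)$ as $\var\to0$. Indeed $H(g_\var)\le H(g)$ by convexity, and $H$ is lower semicontinuous under a bound on the energy.

Taking $t_1=0$ and $\var\to0$ in (\ref{half}), we obtain the reverse of inequality (\ref{entineq}). So (\ref{entineq}) is an equality for all $t$, and therefore
$$H(f(t_1))-H(f(t_2))=\int_{t_1}^{t_2}D(f)\,dt .$$
Subtracting (\ref{half}) from this identity gives (\ref{mono}). $\square$

\section{Estimates for Sobolev and Lebesgue norms}\label{s4}

We first compare $\En_\var(f)$ with the high frequencies of $\sqrt f$. We use the unitary Fourier transform, and de Bruijn's identity
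\begin{equation}\label{bruijn}
\En_\var(f)=\frac12\int_0^\var I(f_\delta)\,d\delta .
\end{equation}

\begin{Lem}\label{lfourier}
Let $f\in L^1_2$ be a probability density and $g=\sqrt f$. With an absolute constant $C$,
$$\int\big(1-e^{-\var|\xi|^2}\big)\,|\hat g(\xi)|^2\,d\xi\le\En_\var(f)\le C\int\ln\big(1+\var|\xi|^2\big)\,|\hat g(\xi)|^2\,d\xi .$$
\end{Lem}

{\bf Proof of Lemma \ref{lfourier}}: Let $N$ be a standard Gaussian vector. Then $\En_\var(f)$ is the expectation of the relative entropy of $f(\cdot-\sqrt\var N)$ with respect to $f_\var$. Relative entropy dominates the squared $L^2$ distance between the square roots. Hence
$$\En_\var(f)\ge\E\,\big\|g(\cdot-\sqrt\var N)-\sqrt{f_\var}\big\|_2^2\ge\E\,\big\|g(\cdot-\sqrt\var N)-G_\var*g\big\|_2^2 ,$$
because the mean minimizes the mean square distance. By Plancherel's formula, this is the lower bound.

For the upper bound, fix $v$ and $\delta$, and put $\Gamma=g(v-\sqrt\delta N)$ and $m=\E\Gamma$. Since $\E N=0$,
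$$\sqrt\delta\,\nabla f_\delta(v)=-\E\big[N(\Gamma-m)(\Gamma+m)\big].$$
Also $\E(\Gamma+m)^2\le4f_\delta(v)$. Therefore $\delta\,|\nabla f_\delta|^2/f_\delta\le4\,\E[|N|^2(\Gamma-m)^2]$. Integrating in $v$, we get
\begin{align*}
\delta\,I(f_\delta)&\le4\int\E\Big[|N|^2\,\big|e^{-i\sqrt\delta\,\xi\cdot N}-e^{-\delta|\xi|^2/2}\big|^2\Big]\,|\hat g|^2\,d\xi\\
&\le C\int\min(1,\delta|\xi|^2)\,|\hat g|^2\,d\xi .
\end{align*}
We conclude with (\ref{bruijn}). $\square$
\medskip

{\bf Proof of Corollary \ref{prop}}: By convexity and lower semicontinuity, $I(f_\delta)\to I(f)$ in $[0,\infty]$ as $\delta\to0$. So $2\En_\var(f)/\var\to I(f)$ by (\ref{bruijn}), and (i) follows from (\ref{mono}).

The monotonicity of $J_s$ is immediate from (\ref{mono}). For $0<s<1$, the integrals of $1-e^{-\var|\xi|^2}$ and of $\ln(1+\var|\xi|^2)$ against $\var^{-1-s}d\var$ are finite multiples of $|\xi|^{2s}$. Lemma \ref{lfourier} and Sobolev's inequality then give (ii).

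Finally, Lemma \ref{lfourier} and (\ref{mono}) show that
$$\sup_{t\ge0}\int_{\var|\xi|^2\ge1}\big|\widehat{\sqrt{f(t)}}\big|^2\,d\xi\le2\,\En_\var(f_{in}),$$
and the right-hand side tends to $0$ with $\var$. As the energy is bounded, $\{\sqrt{f(t)}\}$ is relatively compact in $L^2$. So the orbit is relatively compact in $L^1$, and its weak continuity becomes strong continuity. This is (iii). $\square$
\medskip

{\bf Proof of Corollary \ref{app}}: We first check that, for $s=k/(k+3)$,
\begin{equation}\label{interp}
\|g\|_{H^s}^2\le C\,\big\|\jap v^{-3/2}g\big\|_{H^1}^{2s}\,\big\|\jap v^{k/2}g\big\|_{L^2}^{2(1-s)} .
\end{equation}
Take a smooth partition of unity $(\chi_n)_{n\in{\mathbb Z}^3}$ made of the translates of one compactly supported function. Then
$$\|g\|^2_{H^s}\le C\sum_n\|\chi_ng\|_{H^s}^2\le C\sum_n\big(\jap n^{-3}\|\chi_ng\|_{H^1}^2\big)^s\big(\jap n^{k}\|\chi_ng\|_{L^2}^2\big)^{1-s},$$
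since $3s=k(1-s)$. Hölder's inequality gives (\ref{interp}).

Let $t>0$. By (\ref{entineq}), there is $t_0\in\,]0,\min(t,1)[$ with $D(f(t_0))\le C(1+1/t)$. The moment of order $k$ is bounded on $[0,1]$, by conservation of energy if $k=2$ and by \cite{D} if $k>2$. So (\ref{desv}) and (\ref{interp}) give
$$\|\sqrt{f(t_0)}\|_{H^s}^2\le C(1+1/t)^s .$$
We conclude with $J_s(f(t))\le J_s(f(t_0))$ and Corollary \ref{prop}(ii). $\square$

\section{The Boltzmann equation}\label{s5}

Consider a collision kernel $\alpha(|z|)\,b(\sigma\cdot\sigma')$, where $\sigma$ and $\sigma'$ are the directions of $z$ before and after the collision. Write $\cos\theta=\sigma\cdot\sigma'$. On $b\ge0$ we assume only that
$$c_b:=\int_{\Sp}b(\cos\theta)\,\sin^2\theta\,d\sigma'<\infty .$$
In the variables $(y,z)$, the weak form of the Boltzmann operator is
\begin{gather*}
\langle Q_B(f,f),\varphi\rangle:=\frac12\iint\alpha(|z|)\,F\;{\mathcal B}\Phi\,dv\,dw,\\
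{\mathcal B}\Phi(y,r\sigma):=\int_{\Sp}b\,\big[\Phi(y,r\sigma')-\Phi(y,r\sigma)\big]\,d\sigma' ,
\end{gather*}
where one first averages over the circles on which $\theta$ is constant. Since $\Phi$ is even in $z$, Taylor's formula at $\sigma$ or at $-\sigma$ shows that
\begin{equation}\label{taylor}
|\nabla^2\varphi|\le\jap\cdot^2\quad\Longrightarrow\quad|{\mathcal B}\Phi|\le C\,c_b\,|z|^2(\jap v+\jap w)^2 .
\end{equation}
For $h\ge0$ on $\Sp$, with $h=h(\sigma)$ and $h'=h(\sigma')$, set
$${\mathcal D}(h):=\frac12\iint b\,(h-h')\ln\frac h{h'}\,d\sigma\,d\sigma',\qquad{\mathcal L}(h):=\iint b\,\frac{(h-h')^2}{h+h'}\,d\sigma\,d\sigma' .$$
The entropy dissipation is $D_B(f):=\frac12\int\alpha(r)\,{\mathcal D}(h_\zeta)\,d\zeta$.

\begin{Thm}\label{boltz}
Assume that $c_b<\infty$, and that $\alpha>0$ is of class $C^1$ with $r|\alpha'(r)|\le\frac32\,\alpha(r)$. Then for every probability density $f\in L^1_6$ and every $\var>0$,
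\begin{equation}\label{keyB}
-\langle Q_B(f,f),\psi_\var\rangle\le D_B(f).
\end{equation}
Let moreover $(f(t))_{t\ge0}$ be a family of probability densities, locally bounded in $L^1_6$, with $H(f_{in})<\infty$. Suppose that it satisfies (\ref{entineq}) and (\ref{hsol}) with $D_B,Q_B$ in place of $D,Q$. Then (\ref{entineq}) is an equality, $\En_\var(f(t))$ is nonincreasing for every $\var>0$, and parts (i) and (ii) of Corollary \ref{prop} hold.
\end{Thm}

The proof follows that of Theorem \ref{func}. The next lemma replaces the Cauchy--Schwarz inequality.

\begin{Lem}\label{lpoint}
Let $x,x',\alpha,\beta>0$, $0\le\tilde\alpha\le\alpha$, $\xi\in\R$, and $\lambda=|\ln(\alpha/\beta)|$. Then
\begin{multline*}
\tilde\alpha\,(x-x')\,\xi+\beta\big[x(1-e^{-\xi})+x'(1-e^{\xi})\big]\\
\le\alpha\Big[(x-x')\ln\frac x{x'}+(e^\lambda-1-\lambda)\,\frac{(x-x')^2}{x+x'}\Big].
\end{multline*}
\end{Lem}

{\bf Proof of Lemma \ref{lpoint}}: By homogeneity and symmetry we may take $\beta=1$, $x=e^a$ and $x'=e^{-a}$, with $a\ge0$. Put $S=\sinh a$. Then
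$$(x-x')\ln\frac x{x'}=4aS,\qquad\frac{(x-x')^2}{x+x'}=2S\tanh a .$$
The left-hand side is at most $K(\tilde\alpha)$, where
$$K(c):=\max_\xi\big[2cS\xi+2\cosh a-2\cosh(\xi-a)\big].$$
We have $K(1)=4aS$ and $K'(c)=2S\,(a+\operatorname{arsinh}(cS))\ge0$. So $K(\tilde\alpha)\le K(\alpha)$, and
$$K(\alpha)-4\alpha aS=2S\int_1^\alpha\big(\operatorname{arsinh}(cS)-a\big)\,dc .$$
The integrand vanishes at $c=1$. Its derivative $S/\sqrt{1+c^2S^2}$ is at most $\max(1,1/c)\tanh a$. The right-hand side is therefore at most $2S\tanh a$ times
$$\tfrac12(\alpha-1)^2=\alpha(\cosh\lambda-1)\quad\text{if }\alpha\ge1,\qquad1-\alpha+\alpha\ln\alpha=\alpha(e^\lambda-1-\lambda)\quad\text{if }\alpha\le1 .$$
Since $\cosh\lambda-1\le e^\lambda-1-\lambda$, the lemma follows. $\square$
\medskip

The following lemma replaces Lemmas \ref{lsphere} and \ref{lbessel}. The two estimates (\ref{isv}) in its proof are due to Imbert, Silvestre and Villani \cite{ISV}.

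\begin{Lem}\label{lshellB}
Let $W(\xi):=\frac12\big(e^{3|\xi|/2}-1-\frac32|\xi|\big)$, and let $b$ be integrable. For every even $h\ge0$ in $L^1(\Sp)$ and every $u>0$,
$$\E\big[{\mathcal D}(P_{\tau_u/2}h)+W(\ln R_u)\,{\mathcal L}(P_{\tau_u/2}h)\big]\le{\mathcal D}(h).$$
\end{Lem}

{\bf Proof of Lemma \ref{lshellB}}: The operator $P_\delta$ is an average of rotations, so ${\mathcal D}(P_\delta h)\le{\mathcal D}(h)$ by convexity. By Fatou's lemma we may thus assume that $h$ is smooth and positive. We claim that
\begin{equation}\label{isv}
-\frac d{dt}\,{\mathcal D}(P_th)\ge\frac{c_b}2\,i(P_th),\qquad{\mathcal L}(h)\le\frac{c_b}4\,i(h).
\end{equation}

It is enough to prove the first estimate at $t=0$. On $\Sp\times\Sp$, both $P_th(\sigma)$ and $P_th(\sigma')$ solve the heat equation with generator $|L+L'|^2$, and the fields $L+L'$ preserve the measure $b\,d\sigma\,d\sigma'$. The Hessian of $(x-x')\ln(x/x')$ is the form $(x+x')(dx/x-dx'/x')^2$. With $Y=L\ln h$, we get
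$$-\frac d{dt}\,{\mathcal D}(P_th)\Big|_{t=0}=\iint b\,h(\sigma)\,|Y(\sigma)-Y(\sigma')|^2\ge\iint b\,h(\sigma)\,(Y(\sigma)\cdot\sigma')^2=\frac{c_b}2\,i(h).$$
We used $Y(\sigma')\perp\sigma'$ and $Y(\sigma)\perp\sigma$.

For the second estimate, let $p_l$ be the Legendre polynomial of even degree $l\ge2$. Then $p_l'(x)/x$ is a multiple of the Jacobi polynomial $P^{(1,1/2)}_{l/2-1}(2x^2-1)$. Its modulus on $[-1,1]$ is largest at $x=1$ \cite[Theorem 7.32.1]{S}, where it equals $l(l+1)/2$. Hence
$$1-p_l(\cos\theta)\le\tfrac14\,l(l+1)\sin^2\theta .$$
Expanding the even function $g=\sqrt h=\sum g_l$ in spherical harmonics, we find
$${\mathcal L}(h)\le2\iint b\,(g-g')^2=4\sum_l\|g_l\|_2^2\int b\,(1-p_l)\,d\sigma'\le c_b\,\|\nabla g\|_2^2=\frac{c_b}4\,i(h).$$
This proves (\ref{isv}).

The function $W$ is of class $C^2$. With $q=\frac32|\xi|$, and using $e^q-1\ge q+q^2/2$,
$$\frac12W''+\frac12|W'|-\frac{11}2W=\frac9{16}+\frac{11}4q-\frac{29}{16}(e^q-1)\le\frac9{16}+\frac{15}{16}q-\frac{29}{32}q^2<1 .$$
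Write $\iota(t)=i(P_th)$, so that $\iota'\le-11\iota$ by (\ref{gamma2}). Since $d\ln R=dB/R+du/(2R^2)$, the nonnegative process $W(\ln R)\,\iota(\tau/2)$ has drift at most $R^{-2}\iota(\tau/2)$. It starts from $0$, and so
$$\E\big[W(\ln R_u)\,\iota(\tau_u/2)\big]\le2\,\E\int_0^{\tau_u/2}\iota(t)\,dt .$$
Together with (\ref{isv}), this gives
$$\E\big[W(\ln R_u)\,{\mathcal L}(P_{\tau_u/2}h)\big]\le\frac{c_b}2\,\E\int_0^{\tau_u/2}\iota(t)\,dt\le\E\big[{\mathcal D}(h)-{\mathcal D}(P_{\tau_u/2}h)\big].\quad\square$$
\medskip

{\bf Proof of Theorem \ref{boltz}}: We have $\alpha(r)\,r^2\le C(1+r^{7/2})$. By (\ref{taylor}), Lemma \ref{lgrowth} and dominated convergence, it is enough to prove (\ref{keyB}) for integrable $b$, and with $\tilde\alpha=\alpha\,1_{[\delta,1/\delta]}$ in place of $\alpha$ on the left-hand side.

Between two spheres centered at the origin, Gaussian convolution in $z$ acts by a kernel that depends only on the angle. Such kernels commute with each other. So ${\mathcal G}$ commutes with ${\mathcal B}$, and the quantity to be bounded is
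$$X:=-\frac12\iint{\mathcal G}(\tilde\alpha F)\;{\mathcal B}\ln F_\var .$$
For $\zeta'=(y',\rho)$ and $\sigma,\sigma'\in\Sp$, set
$$x_\zeta=F^\zeta(y',\rho\sigma),\qquad x'_\zeta=F^\zeta(y',\rho\sigma'),\qquad\xi=\ln\frac{F_\var(y',\rho\sigma)}{F_\var(y',\rho\sigma')} .$$
Symmetrizing in $(\sigma,\sigma')$, we get
$$X=\frac14\int d\zeta'\iint b\,d\sigma\,d\sigma'\int\tilde\alpha(r)\,(x_\zeta-x'_\zeta)\,\xi\,d\zeta .$$
Since $e^\xi=\int x_\zeta\,d\zeta\big/\int x'_\zeta\,d\zeta$, we have
$$\int\big[x_\zeta(1-e^{-\xi})+x'_\zeta(1-e^\xi)\big]\,d\zeta=0 .$$
We add $\beta=\alpha(\rho)$ times this identity to the inner integral and apply Lemma \ref{lpoint}. Here $\lambda\le\frac32|\ln(\rho/r)|$, so $e^\lambda-1-\lambda\le2W(\ln(\rho/r))$. Therefore
$$X\le\frac12\int\alpha(r)\int\Big[{\mathcal D}\big(F^\zeta(y',\rho\,\cdot)\big)+W\big(\ln\tfrac\rho r\big)\,{\mathcal L}\big(F^\zeta(y',\rho\,\cdot)\big)\Big]\,d\zeta'\,d\zeta .$$
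Lemma \ref{lskew} applies to ${\mathcal D}$ and to ${\mathcal L}$. By that lemma and Lemma \ref{lshellB}, the integral in $\zeta'$ is at most ${\mathcal D}(h_\zeta)$. This proves (\ref{keyB}).

Let now $f$ be a solution as in the statement. The bound (\ref{taylor}) also holds for test functions with values in a Banach space. We apply it to $v\mapsto G_\var(\cdot-v)\in L^1_2$. It shows that $\pa_tf_\var$ is bounded in $L^1_2$, locally in time. Since $|\ln f_\var|\le C\jap v^2$, identity (\ref{chain}) holds with $Q_B$ in place of $Q$. The proofs of Theorem \ref{main} and of Corollary \ref{prop}(i),(ii) now apply, with (\ref{keyB}) in place of (\ref{key}). $\square$

\section{Conclusions and open questions}

For the homogeneous Landau equation with Coulomb interaction, as for hard spheres, the entropy below each velocity scale decreases. The H-theorem and the decay of the Fisher information are the two extreme cases of this fact. In the Coulomb case it holds for every H-solution, and it bounds the regularity of the solution at all times by that of its datum.

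We do not prove uniqueness of H-solutions for data that only have finite mass, energy and entropy. Theorem \ref{main} shows that small scales carry uniformly little entropy, but it does not prevent a perturbation from growing out of them.

The ranges of exponents are probably not optimal. In Lemma \ref{lbessel}, the Coulomb exponent is exactly the last one allowed by the martingale $e^{-6\tau}R^3$, whereas the Fisher information decreases for $|\gamma|\le\sqrt{22}$ \cite{GS,Ji1}. We do not know whether $\En_\var$ decreases for the Landau equation with $\gamma<-3$, or for the Boltzmann equation with inverse power forces and $\gamma<-3/2$.

\bigskip
\begin{center}
{\bf Appendix: The Fisher information of even functions on the sphere}
\end{center}
\bigskip

We prove (\ref{gamma2}), following the method of \cite{GS,Ji1}. Let $h$ be smooth, positive and even. Write $[\,\cdot\,]=\int(\cdot)\,h\,d\sigma$ and $p=\nabla\ln h$, so that $i:=i(h)=[\,|p|^2]$. By Bochner's formula on $\Sp$,
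$$\frac d{dt}\,i(P_th)\Big|_{t=0}=-2\,\big[\,|\nabla^2\ln h|^2\big]-2i .$$
It is thus enough to show that $[\,|\nabla^2\ln h|^2]\ge\frac92\,i$.

Set
$$M:=\frac{2\nabla^2\sqrt h}{\sqrt h}=\nabla^2\ln h+\frac12\,p\otimes p,\qquad m:=\operatorname{tr}M .$$
Let $M_0$ and $N_0$ be the traceless parts of $M$ and of $p\otimes p$, so that $|N_0|^2=|p|^4/2$. We have the three relations
$$[m^2]\ge6i,\qquad[\,|M_0|^2]=\tfrac12[m^2]-i,\qquad[\,m|p|^2]=\big[\tfrac14|p|^4-M_0:N_0\big].$$
The first holds because $\sqrt h$ is even, and the first nonzero eigenvalue of $-\Delta_{\Sp}$ on even functions is $6$. The second is the integrated Bochner formula for $\sqrt h$. The third is the identity $\int\operatorname{div}(h\,|p|^2p)\,d\sigma=0$.

Since $|\nabla^2\ln h|^2=|M_0-\frac12N_0|^2+\frac12(m-\frac12|p|^2)^2$, the third relation gives
$$\big[\,|\nabla^2\ln h|^2\big]=\Big[\tfrac34|M_0|^2+\tfrac12m^2+\tfrac14|M_0-N_0|^2\Big].$$
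By the first two, this is at least $\frac78[m^2]-\frac34\,i\ge\frac92\,i$. $\square$

\end{document}
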